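\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0pt}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\title{A Complete Intersection Theorem for $r$-wise $t$-intersecting\\ Uniform Families with Large $r$ or $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Frankl conjectured in 1977 that the maximum size of a family of $k$-subsets of $[n]$, any $r$ of which share $t$ elements, is
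\[
\max_i\left|\left\{F\in\binom{[n]}k:|F\cap[t+ri]|\ge t+(r-1)i\right\}\right|.
\]
The case $r=2$ is the Ahlswede--Khachatrian theorem, and the Erd\H os matching problem is a boundary case. The question is nontrivial when $k-t<(1-1/r)(n-t)$.

For every $\eps>0$ and all but finitely many pairs $(r,t)$ with $r\ge3$, we prove the conjecture for all $n$ and $k$ with $k-t\le(1-\eps)(1-1/r)(n-t)$. We also determine the largest $h$-uniform hypergraphs in which any $r$ edges span at most $q$ vertices, whenever $q\le(1-\eps)n$ and $rh-q$ exceeds a constant depending on $r$ and $\eps$. The main tool is a sharp exponential moment inequality on the discrete cube with dimension-free stability.
\end{abstract}

\section{Introduction}

\subsection{Multiply intersecting uniform families}

A family $\F\subseteq\binom{[n]}k$ is \emph{$r$-wise $t$-intersecting} if any $r$ of its members, not necessarily distinct, have at least $t$ common elements. We ask how large such a family can be. Put
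\[
d=(r-1)(n-t)-r(k-t).
\]
Any $r$ sets of size $k$ share at least $t-d$ elements, so the condition is empty unless $d\ge1$. We assume $1\le t\le k$ and $d\ge1$ throughout.

For $0\le i\le(k-t)/(r-1)$, the \emph{Frankl family}
\[
\A_i=\left\{F\in\binom{[n]}k:|[t+ri]\setminus F|\le i\right\}
\]
is $r$-wise $t$-intersecting, since $r$ members together miss at most $ri$ points of $[t+ri]$. Write $M=\max_i|\A_i|$.

\begin{conjecture}[Frankl~\cite{F77}; see also~\cite{FW1}]\label{conj}
Every $r$-wise $t$-intersecting family $\F\subseteq\binom{[n]}k$ satisfies $|\F|\le M$.
\end{conjecture}

For $r=2$, after work of Erd\H os, Ko and Rado~\cite{EKR}, Frankl~\cite{F78}, Wilson~\cite{W}, and Frankl and F\"uredi~\cite{FF}, the conjecture became the Complete Intersection Theorem of Ahlswede and Khachatrian~\cite{AK}.

For $r\ge3$, most results concern the range in which the star $\A_0$ is optimal. Frankl~\cite{F76} settled $t=1$. Frankl and Wang~\cite{FW1} proved that the star is optimal for $n\ge(2.5t)^{1/(r-1)}(k-t)+k$, and in~\cite{FW2} they found its exact range of optimality for $r=3$ and large $t$. Results in which the optimal index is at or near its largest possible value are discussed in Section~\ref{sec:union}.

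Typically, however, the optimal index is far from both ends. For example, it is about $t/\sqrt5$ when $r=3$, $t$ is large and $n=2k$ is much larger. Many Frankl families then have almost the same size. To our knowledge, Conjecture~\ref{conj} was not known in any such range for $r\ge3$.

Our main theorem covers all but an $\eps$-fraction of the nontrivial values of $k$.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is $T=T(\eps)$ with the following property. Let $r\ge3$ and $\max\{r,t\}\ge T$, and suppose that
\[
k-t\le(1-\eps)\left(1-\frac1r\right)(n-t).
\]
Then every $r$-wise $t$-intersecting family $\F\subseteq\binom{[n]}k$ satisfies $|\F|\le M$. If $t\ge2$ and $d\ge r$, then equality holds only when $\F$ is isomorphic to a Frankl family.
\end{theorem}

Taking $\eps=1/4$ shows that, apart from finitely many pairs $(r,t)$, the conjecture holds in the whole Ahlswede--Khachatrian range $n>2k-t$.

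\subsection{Unions of edges and the Erd\H os Matching Conjecture}\label{sec:union}

Put $h=n-k$ and $q=n-t$. Taking complements turns $\F$ into an $h$-uniform hypergraph in which any $r$ edges span at most $q$ vertices, and $d=rh-q$. After relabelling, the Frankl families become
\[
\mathcal K_a=\left\{G\in\binom{[n]}h:|G\cap[ra-d]|\ge a\right\},\qquad \frac d{r-1}\le a\le h.
\]
This is the form in which Frankl and Kupavskii~\cite{FK} stated Conjecture~\ref{conj}. They proved that the smallest $a$ is optimal when $n\ge C(r,d)h$, and they treated several cases with small $h$ or $q$.

For $d=1$ the condition forbids $r$ pairwise disjoint edges. The Erd\H os Matching Conjecture~\cite{E} asserts that $\mathcal K_1$ or $\mathcal K_h$ is then optimal. Following~\cite{F13,FK2,CLZ}, Chi, Sun and Wang~\cite{CSW} recently proved it for fixed $h$ and all large $r$. Our second theorem concerns the opposite regime, in which $r$ is fixed and the uniformity is large.

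\begin{theorem}\label{thm:union}
For every $r\ge3$ and $0<\eps<1$ there is $T=T(r,\eps)$ with the following property. Let $h\le q\le\min\{(1-\eps)n,\ rh-T\}$. If any $r$ edges of $\mathcal G\subseteq\binom{[n]}h$ span at most $q$ vertices, then
\[
|\mathcal G|\le\max_a|\mathcal K_a|,
\]
with equality only when $\mathcal G$ is isomorphic to some $\mathcal K_a$.
\end{theorem}

We do not prove Conjecture~\ref{conj} in full. For fixed $r$, the cases left open have $t$ bounded, or $d$ bounded, or $t+d=o(n)$. In particular, we do not settle the remaining cases of the Erd\H os Matching Conjecture. We have not computed the constants $T$.

\subsection{Proof outline for Theorems~\ref{thm:main} and~\ref{thm:union}}

As in~\cite{CLZ,CSW}, a sharp probability inequality gives the approximate structure of a large family, and a local argument gives the exact bound. The fractional covers used there are replaced by Frankl's lattice paths~\cite{F78,F87}.

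In a shifted family, the sum of the paths of any $r$ members reaches height zero. A typical path that reaches zero has a sharp peak, and two paths with distant sharp peaks violate this condition. Hence almost all members of a large family peak in one window of bounded length (Lemma~\ref{lem:localize}).

For each pattern $X$ in this window, we record how low a member with that pattern can enter it. This gives a function $S$ with $\sum_{l=1}^rS(X_l)\le|X_1\cap\dots\cap X_r|$. The size of the family is at most about $M\cdot\E e^{\theta S}$, for a parameter $\theta$ determined by $n,k,r,t$. Theorem~\ref{thm:moment} shows that $\E e^{\theta S}\le1$, and that near equality forces $S$ to come from a Frankl family. Finally, close to $\A_i$, the sets gained outside $\A_i$ are fewer than those lost inside it (Lemmas~\ref{lem:sparse} and~\ref{lem:dense}).

Section~\ref{sec:paths} sets up the notation, and Section~\ref{sec:moment} proves the inequality. Sections~\ref{sec:structure} and~\ref{sec:local} contain the approximate and exact arguments. Section~\ref{sec:proofs} completes the proofs and gives a version for product measures.

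\section{Lattice paths and levels}\label{sec:paths}

From now on $r\ge3$. For $x<y$, the \emph{shift} $s_{xy}$ replaces $y$ by $x$ in each member containing $y$ but not $x$, unless the new set is already present. Shifts preserve the size and the $r$-wise $t$-intersecting property. Finitely many of them make a family \emph{shifted}, that is, invariant under all shifts~\cite{F87}. Until Section~\ref{sec:proofs}, the family $\F\subseteq\binom{[n]}k$ is shifted and $r$-wise $t$-intersecting.

\subsection{Paths of shifted families}

The points of $[n]\setminus F$ are the \emph{holes} of $F$. The \emph{path} of $F$ is
\[
W_F(x)=x-t-r\,|[x]\setminus F|\qquad(0\le x\le n).
\]
It runs from $-t$ to $-d$, rising by $1$ at an element and falling by $r-1$ at a hole.

\begin{lemma}[Frankl~\cite{F87}; see also {\cite[Section~2]{FW1}}]\label{lem:hit}
For any $F_1,\dots,F_r\in\F$ there is $x$ with $W_{F_1}(x)+\dots+W_{F_r}(x)\ge0$.
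\end{lemma}

\begin{fact}\label{fact:move}
If $U\subseteq[n]$ and $|U|=t+ri$, then at most $|\F\cap\A_i|$ members of $\F$ have at most $i$ holes in $U$.
\end{fact}

\begin{proof}
Let $x<y$ with $x\notin U$ and $y\in U$, and put $U'=U-y+x$. A member counted for $U$ but not for $U'$ contains $y$ and misses $x$. Replacing $y$ by $x$ maps it injectively to a member counted for $U'$ but not for $U$. Repeat until $U=[t+ri]$.
\end{proof}

\subsection{Levels and their weights}

A \emph{level} is an integer $j$ with $0\le j\le(k-t)/(r-1)$. Put
\[
m_j=t+rj,\quad n_j=n-m_j,\quad k_j=k-t-(r-1)j,\quad \pi_j=\frac j{m_j},\quad p_j=\frac{k_j}{n_j}.
\]
Then $d=(r-1)n_j-rk_j$, and therefore
\begin{equation}\label{eq:drift}
r\pi_j=1-\frac t{m_j},\qquad r(1-p_j)=1+\frac d{n_j}.
\end{equation}
Thus $\pi_j$ increases and $p_j$ decreases with $j$. The number of $k$-sets with exactly $j+z$ holes in $[m_j]$ is $w_{j,z}=\binom{m_j}{j+z}\binom{n_j}{k_j+z}$, and
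\begin{equation}\label{eq:vertical}
\frac{w_{j,z-1}}{w_{j,z}}=\frac{j+z}{m_j-j-z+1}\cdot\frac{k_j+z}{n_j-k_j-z+1}.
\end{equation}
Let $\C_j\subseteq\A_j$ consist of the $k$-sets with $W_F(m_j)=0$. Put $w_j=|\C_j|=w_{j,0}$ and $w=\max_jw_j\le M$.

By Lemma~\ref{lem:hit}, the path of each $F\in\F$ reaches zero. It first does so at $m_j$ for some level $j$, which we call the \emph{centre} of $F$. In particular $F\in\C_j$.

Write $f(x)=x(1-x)^{r-1}$. This function increases on $[0,1/r]$ and decreases on $[1/r,1]$.

\begin{fact}\label{fact:ratio}
If $j$ and $j+1$ are levels, then $w_{j+1}/w_j=\varphi_j/\psi_j$ for numbers with the following properties.
\begin{enumerate}
\item We have $\varphi_j\le p_j^{r-1}$ and $\psi_j\ge\pi_{j+1}/3$.
\item If $r$ is fixed and $t,d\to\infty$, then $\varphi_j=f(1-p_j)+o(1)$ and $\psi_j=f(\pi_j)+o(1)$, uniformly in $j$. Moreover, $\pi_{j+1}=\pi_j+o(1)$ and $p_{j+1}=p_j+o(1)$.
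\end{enumerate}
\end{fact}

\begin{proof}
Let $\varphi_j$ and $\psi_j$ be the proportions of sets in $\C_j$ and $\C_{j+1}$, respectively, whose only hole in $[m_{j+1}]\setminus[m_j]$ is $m_{j+1}$. These are the same sets, so $w_j\varphi_j=w_{j+1}\psi_j$. Sampling without replacement gives $\varphi_j\le p_j^{r-1}$ and
\[
\psi_j=\pi_{j+1}\prod_{a=1}^{r-1}\left(1-\frac j{m_{j+1}-a}\right)\ge\pi_{j+1}\left(1-\frac1r\right)^{r-1}.
\]
This proves (i). Part (ii) holds because $m_j\ge t$ and $n_j\ge d/(r-1)$.
\end{proof}

We use Hoeffding's inequality~\cite{H} in the following form. A hypergeometric variable with $u$ draws exceeds its mean by at least $v\ge0$ with probability at most $e^{-2v^2/u}$, and the same bound holds for the lower tail.

Call $(\pi,p)$ a \emph{conjugate pair} if $0<\pi<1/r<1-p<1$ and $f(\pi)=f(1-p)$. For such a pair put $\theta=r\log((1-\pi)/p)>0$.

\begin{fact}\label{fact:conj}
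Every conjugate pair satisfies the following.
\begin{enumerate}
\item We have $e^\theta=(1-\pi)(1-p)/(\pi p)$ and $pe^{\theta/r}+(1-p)e^{\theta/r-\theta}=1$.
\item We have $(r-1)\pi<p$ and $1-\pi<(r-1)(1-p)$.
\end{enumerate}
\end{fact}

\begin{proof}
With $\alpha=e^{-\theta/r}<1$ we have $p=\alpha(1-\pi)$ and $\pi=\alpha^{r-1}(1-p)$, which gives (i). These equations also give $(1-\alpha)(1-\pi)=(1-\alpha^{r-1})(1-p)$. Hence
\[
\frac{1-\pi}{1-p}=\sum_{a=0}^{r-2}\alpha^a<r-1<\sum_{a=0}^{r-2}\alpha^{-a}=\frac p\pi.\qedhere
\]
\end{proof}

\section{A sharp exponential moment inequality}\label{sec:moment}

Let $I$ be a finite set. The measure $\mu_p$ on $2^I$ includes each point independently with probability $p$. For $J\subseteq I$ put
\[
V_J(X)=\frac{|J|}r-|J\setminus X|.
\]
By Fact~\ref{fact:conj}(i), the function $e^{\theta V_J}$ has mean one under $\mu_p$. It is essential below that the constant $C$ does not depend on $|I|$.

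\begin{theorem}\label{thm:moment}
For every conjugate pair $(\pi,p)$ there is $C=C(r,p)$ with the following property. Suppose that $S:2^I\to\mathbb Z$ satisfies
\begin{equation}\label{eq:valid}
0\le S(X\cup\{x\})-S(X)\le1,\qquad \sum_{l=1}^rS(X_l)\le|X_1\cap\dots\cap X_r|
\end{equation}
for all arguments. Let $X$ have law $\mu_p$ and put $\Delta=1-\E e^{\theta S(X)}$.
\begin{enumerate}
\item We have $\Delta\ge0$.
\item There is $J\subseteq I$ with $r$ dividing $|J|$ such that $\E\bigl[e^{\theta S}\mathbf 1_{\{S\ne V_J\}}\bigr]\le C\Delta$.
\end{enumerate}
\end{theorem}

The proof adapts the method of bounded differences~\cite{McD}. We form the Doob martingale under one measure and take exponential moments under another.

\begin{proof}
Let $\E^*$ denote expectation under $\mu_{1-1/r}$. Colour $I$ uniformly at random with $r$ colours. The complements of the colour classes have this law and have empty intersection. Thus $\E^*S\le0$.

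Reveal the points of $I$ one at a time. The current \emph{slope} $y(x)\in[0,1]$ of an unrevealed point $x$ is the $\E^*$-expectation of $S(X\cup\{x\})-S(X\setminus\{x\})$, given what has been revealed. Let $J$ be the set of points with initial slope greater than $1/2$. Call $|y(x)-\mathbf 1_J(x)|$ the \emph{error} of $x$. At step $j$ we reveal a point $x_j$ of largest error, breaking ties by a fixed rule. Let $y_j$ and $u_j$ be its slope and error just before this step.

Let $S_j$ be the $\E^*$-expectation of $S$ given the first $j$ steps. Then $S_0\le0$, $S_{|I|}=S$, and
\[
S_j-S_{j-1}=y_j\omega_j,\qquad\text{where }\omega_j=1/r-\mathbf 1_{\{x_j\notin X\}}.
\]
Put $\chi(y)=pe^{\theta y/r}+(1-p)e^{\theta y/r-\theta y}$. This function is strictly convex and $\chi(0)=\chi(1)=1$. Hence $1-\chi(y)\ge c\min\{y,1-y\}$ on $[0,1]$ for some $c=c(r,p)>0$. Under $\mu_p$, the conditional mean of $e^{\theta S_j}$ given the first $j-1$ steps is $e^{\theta S_{j-1}}\chi(y_j)$. Summing over $j$ gives
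\begin{equation}\label{eq:loss}
0\le\E\sum_je^{\theta S_{j-1}}\bigl(1-\chi(y_j)\bigr)=e^{\theta S_0}-\E e^{\theta S}\le\Delta.
\end{equation}
This proves (i), and shows that $e^{\theta S_0}\ge1-\Delta$.

For (ii) we may assume that $\Delta$ is below a small constant, since otherwise the empty set works with a large $C$. In particular, $S_0>-1/(2r)$. Let $\tau$ be the first $j$ with $u_1+\dots+u_j\ge1/(2r)$, and let $\tau=\infty$ if there is none.

Under $\mu_{1-1/r}$, the error of an unrevealed point is a nonnegative martingale, and each outcome of a step has probability at least $1/r$. So one step multiplies an error by at most $r$, and $u_j\le ru_{j-1}$ by the choice of $x_{j-1}$. Also $u_1\le1/2$. It follows that $u_j\le1/2$, and hence $1-\chi(y_j)\ge cu_j$, for every step $j\le\tau$.

Put $U_j=\sum_{l\le j}\mathbf 1_J(x_l)\omega_l$. Then $U_{|I|}=V_J$ and
\begin{equation}\label{eq:track}
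|S_j-S_0-U_j|\le u_1+\dots+u_j.
\end{equation}
Thus $S_{j-1}\ge U_{j-1}-1/r$ for $j\le\tau$. Let $\widetilde\Prob$ have density $e^{\theta V_J}$ with respect to $\mu_p$. The process $e^{\theta U_j}$ is a $\mu_p$-martingale, and $u_j\mathbf 1_{\{j\le\tau\}}$ is determined by the first $j-1$ steps. Therefore \eqref{eq:loss} yields
\[
\Delta\ge ce^{-\theta/r}\,\widetilde\E\sum_{j\le\min\{\tau,|I|\}}u_j\ge\frac{ce^{-\theta/r}}{2r}\,\widetilde\Prob(\tau<\infty).
\]
If $\tau=\infty$, then $|S-V_J|<1/r$ by \eqref{eq:track}, so $S=V_J$ because both are multiples of $1/r$. Hence $\widetilde\Prob(S=V_J)\ge1-C\Delta>0$. As $S$ is integer valued, $r$ divides $|J|$. Finally,
\[
\E\bigl[e^{\theta S}\mathbf 1_{\{S\ne V_J\}}\bigr]=1-\Delta-\widetilde\Prob(S=V_J)\le C\Delta.\qedhere
\]
\end{proof}

\section{Structure of nearly extremal families}\label{sec:structure}

In this section we consider a sequence of parameters $(n,k,r,t)$ and shifted families with $|\F|\ge(1-o(1))M$. We suppress the index. For a fixed $0<\eps<1$, the sequence is assumed to be of one of three types.
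\begin{enumerate}[label=\textup{(\Roman*)}]
\item The number $r$ is fixed, $t,d\to\infty$, and $\max\{t,d\}\ge\eps n$.
\item We have $r\to\infty$ and $p_0\le1-\eps$.
\item The numbers $r$, $n-t$ and $k-t$ are fixed, and $t\to\infty$.
\end{enumerate}
Assertions are meant for all sufficiently late terms.

\subsection{Localization of the centres}

Given $\delta>0$, the \emph{$j$-width} of $F\in\C_j$ is the least integer $u\ge0$ such that
\[
W_F(x)\le-\delta|x-m_j|\qquad\text{whenever }|x-m_j|>u.
\]

\begin{lemma}\label{lem:regular}
For a sequence of type \textup{(I)} or \textup{(II)} there are constants $0<\delta\le1/2$ and $c>0$, and for each term a set of \emph{regular} levels, such that the following hold.
\begin{enumerate}
\item The sum of $w_j$ over the irregular levels is $o(w)$.
\item If $j$ is regular and $u\ge1$, then at most $2e^{-cu}w_j$ sets in $\C_j$ have $j$-width $u$.
\item Regular levels satisfy $\min\{t/m_j,d/n_j\}\ge2\delta$ in type \textup{(I)}, and $\pi_j\le(1-\eps)^{r/2}$ in type \textup{(II)}.
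\end{enumerate}
\end{lemma}

\begin{proof}
We take (iii) as the definition of a regular level. A set of $j$-width $u\ge1$ has $W_F(m_j-u)>-\delta u$ or $W_F(m_j+u)>-\delta u$.

\emph{Type \textup{(I)}.} Choose $\delta<\eps/4$ so small that both numbers $f((1\pm4\delta)/r)$ exceed both numbers $f((1\pm\eps)/r)$. For a uniformly random $F\in\C_j$, the means of $W_F(m_j-u)$ and $W_F(m_j+u)$ are $-ut/m_j$ and $-ud/n_j$. Hoeffding's inequality gives (ii) with $c=2\delta^2/r^2$.

Suppose that some level has $t/m_j<2\delta$. Then $t<\eps n$, so $d/n_l\ge\eps$ for every level $l$. By \eqref{eq:drift} and Fact~\ref{fact:ratio}(ii), there is a constant $\kappa<1$ with $w_{l+1}\le\kappa w_l$ whenever $t/m_l\le4\delta$. The number of levels with $2\delta\le t/m_l\le4\delta$ tends to infinity. So the levels with $t/m_l<2\delta$ have total weight $o(w)$.

Similarly, if some level has $d/n_j<2\delta$, then $t\ge\eps n$, and $w_l\le\kappa w_{l+1}$ whenever $d/n_l\le4\delta$. The last level has $k_l\le r-2$ and so $n_l\le d/2+r$. Hence the number of levels with $2\delta\le d/n_l\le4\delta$ tends to infinity, and (i) follows.

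\emph{Type \textup{(II)}.} Take $\delta=1/2$. The irregular levels form a final segment not containing $0$. By Fact~\ref{fact:ratio}(i), each satisfies $w_j\le3(1-\eps)^{r/2-1}w_{j-1}$. This proves (i).

Let $j$ be regular. If $W_F(m_j-u)>-u/2$, then the last $u$ points of $[m_j]$ contain at least $a=\lceil u/(2r)\rceil$ holes. This has probability at most
\[
\binom ua\pi_j^a\le(2er\pi_j)^a\le(1-\eps)^{ra/4}\le(1-\eps)^{u/8}.
\]
If $W_F(m_j+u)>-u/2$, then the $u$ points after $m_j$ contain fewer than $3u/(2r)\le\eps u/2$ holes. Since $1-p_j\ge\eps$, this has probability at most $e^{-\eps^2u/2}$.
\end{proof}

Let $\F_H$ consist of the members of $\F$ whose centre $j$ is regular and whose $j$-width is at most $H$.

\begin{lemma}\label{lem:localize}
For a sequence of type \textup{(I)} or \textup{(II)} the following hold.
\begin{enumerate}
\item A member of $\F_H$ with centre $j$ satisfies $W_F(x)\le2H-\delta|x-m_j|$ for all $x$.
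\item The centres of any two members of $\F_H$ differ by at most $6H/(r\delta)$.
\item For every $\eta>0$ there is a constant $H$ with $|\F\setminus\F_H|\le\eta w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path is negative before $m_j$ and rises by at most one per step. So $W_F(x)\le H$ for $|x-m_j|\le H$, and (i) follows.

Given members with centres $j$ and $j'$, apply Lemma~\ref{lem:hit} to $\lfloor r/2\rfloor\ge r/3$ copies of one and $\lceil r/2\rceil$ copies of the other. By (i), we get $0\le2rH-(r/3)\delta|m_j-m_{j'}|$. This proves (ii).

By (ii), the members of $\F_u$ have at most $1+2u/\delta$ different centres. Lemma~\ref{lem:regular} now gives
\[
|\F\setminus\F_H|\le o(w)+\sum_{u>H}(1+2u/\delta)\,2e^{-cu}w,
\]
which proves (iii).
\end{proof}

\subsection{Approximation by a Frankl family}

\begin{proposition}\label{prop:approx}
After passing to a subsequence, one of the following holds.
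\begin{enumerate}
\item \textup{(Sparse case.)} There is an integer $g$ with $2\le g\le r-1$ such that, for every $\eta>0$, each late term has a level $i$ with
\[
p_i\le1-1/g,\qquad r^2\pi_i\le\eta,\qquad w\le2w_i,\qquad|\C_i\setminus\F|\le\eta w_i.
\]
\item \textup{(Dense case.)} The sequence has type \textup{(I)}, and there is a conjugate pair $(\pi,p)$ such that, for every $\eta>0$, each late term has a level $i$ with
\[
|\pi_i-\pi|\le\eta,\qquad|p_i-p|\le\eta,\qquad|\C_i\setminus\F|\le\eta w_i.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $|\F\setminus\C_i|\le\eta'w$, then $|\F\cap\C_i|\ge(1-\eta'-o(1))w$. For small $\eta'$ this implies the last two inequalities in (i).

In type (III) we have $w_j=\Theta(t^j)$, so $|\F\setminus\C_i|=o(w)$ for the last level $i$. Here $\pi_i\to0$. Since $k_i\le r-2$ and $k_i<n_i$, we may take $g=r-1$.

In type (II), for fixed $H$ and large $r$, all members of $\F_H$ have the same regular centre by Lemma~\ref{lem:localize}(ii). Thus (i) holds with $g=\lceil1/\eps\rceil$.

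Now consider type (I). Fix $H_0$ with $|\F_{H_0}|\ge w/2$. The members of $\F_{H_0}$ have boundedly many centres, so one of these centres, $j_0$, satisfies $w_{j_0}\ge c_0w$ for a constant $c_0>0$. Pass to a subsequence with $\pi_{j_0}\to\pi$ and $p_{j_0}\to p$. Regularity and \eqref{eq:drift} give $\pi<1/r<1-p$. Levels at bounded distance from $j_0$ have the same limits.

Suppose that $f(1-p)>f(\pi)$. Then $p>0$ and $k_{j_0}\to\infty$, so $j_0+l$ is a level for each fixed $l\ge0$. By Fact~\ref{fact:ratio}(ii), $w_{j_0+l}>w$ for a large fixed $l$, which is impossible. If $f(\pi)>f(1-p)$, then $j_0\to\infty$ and the levels $j_0-l$ give the same contradiction. So either $\pi=p=0$ or $(\pi,p)$ is a conjugate pair.

Fix a small $\eta'>0$ and $H\ge H_0$ with $|\F\setminus\F_H|\le\eta'w$. All centres of $\F_H$ are within $6H/(r\delta)$ of $j_0$.

\medskip\noindent\textbf{Case 1. $\pi=p=0$.}
For each such centre $j$, all but $o(w)$ sets in $\C_j$ contain the last $H$ points of $[m_j]$ and miss the next $H$ points. If such a set has $j$-width at most $H$, then its $j$-width is zero. Hence $|\F_H\setminus\F_0|=o(w)$. The members of $\F_0$ have a single centre, so (i) holds with $g=2$.

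\medskip\noindent\textbf{Case 2. $(\pi,p)$ is a conjugate pair.}
Fix an integer $K>8H/(r\delta)$. Put $a=j_0-K$ and $I=[m_{a+2K}]\setminus[m_a]$. All of $a,\dots,a+2K$ are levels, with weights $(1+o(1))w_{j_0}$. By Lemma~\ref{lem:localize}(i), the path of each member of $\F_H$ is negative outside $I$.

Write $z(F)=|[m_a]\setminus F|-a$, so that $W_F(m_a)=-rz(F)$. For $F_1,\dots,F_r\in\F_H$, the point supplied by Lemma~\ref{lem:hit} lies in $I$. The sum of the $r$ paths rises by $r$ at a common element and does not rise elsewhere. Therefore
\begin{equation}\label{eq:window}
\sum_{l=1}^rz(F_l)\le|F_1\cap\dots\cap F_r\cap I|.
\end{equation}
In particular, $1\le z(F)\le2K$ on $\F_H$. For $X\subseteq I$ define
\[
S(X)=\max_{F\in\F_H}\bigl(z(F)-|(F\cap I)\setminus X|\bigr).
\]
The first condition in \eqref{eq:valid} is clear. The second follows from \eqref{eq:window}, because a point of $I\cap\bigcap_lF_l$ lies in $\bigcap_lX_l$ or in some $(F_l\cap I)\setminus X_l$. Moreover, $S$ is bounded along the sequence, and $z(F)\le S(F\cap I)$ for $F\in\F_H$.

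By \eqref{eq:vertical} and Fact~\ref{fact:conj}(i), for fixed $z$ the number of $k$-sets with $z(F)=z$ and $F\cap I=X$ is $(1+o(1))e^{\theta z}\mu_p(X)w_{j_0}$. For $j=a$, the ratio \eqref{eq:vertical} is at most $e^{-\theta}+o(1)$, uniformly in $z\le0$, so these estimates may be summed. With $N=w_{j_0}/(1-e^{-\theta})\ge c_0w$, we obtain
\begin{equation}\label{eq:count}
\left|\left\{F\in\tbinom{[n]}k:F\cap I=X,\ z(F)\le y\right\}\right|=(1+o(1))e^{\theta y}\mu_p(X)N
\end{equation}
for every fixed integer $y$. The same computation gives $|\A_j|=(1+o(1))N$ for $a\le j\le a+2K$.

Let $\Delta=1-\E e^{\theta S}$. Taking $y=S(X)$ in \eqref{eq:count} and summing over $X$, we find
\[
(1-o(1))N\le|\F|\le\eta'w+(1-\Delta+o(1))N.
\]
Hence $\Delta\le\eta'/c_0+o(1)$. Let $J$ be given by Theorem~\ref{thm:moment}, and put $i=a+|J|/r$. By \eqref{eq:count}, at most $(C\Delta+o(1))N$ members of $\F_H$ have $S(F\cap I)\ne V_J(F\cap I)$. Every other member of $\F_H$ has $z(F)\le V_J(F\cap I)$, which says that it has at most $i$ holes in the $m_i$-set $[m_a]\cup J$.

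Fact~\ref{fact:move} now gives $|\F\setminus\A_i|\le C'\eta'N$, where $C'$ does not depend on $\eta'$. Since $|\F|\ge|\A_i|-o(N)$, we conclude that $|\C_i\setminus\F|\le|\A_i\setminus\F|\le(C'\eta'+o(1))N$. As $N/w_i\to1/(1-e^{-\theta})$ and $\eta'$ is arbitrary, (ii) holds.
\end{proof}

\section{Exact bounds near a Frankl family}\label{sec:local}

Fix a level $i$ and write $m=m_i$. In both cases of Proposition~\ref{prop:approx} we will prove
\begin{equation}\label{eq:goal}
|\F\setminus\A_i|\le\tfrac23\,|\C_i\setminus\F|.
\end{equation}
Let $\F^{(z)}$ consist of the members with exactly $i+z$ holes in $[m]$, so that $\F\setminus\A_i=\bigcup_{z\ge1}\F^{(z)}$. Let $\zeta_F(u)$ count the holes of $F$ among the last $u$ points of $[m]$. Let $\xi_F(u)$ count the elements of $F$ among the first $u$ points after $m$. For $F\in\F^{(z)}$,
\begin{equation}\label{eq:near}
W_F(m-u)=r\zeta_F(u)-u-rz,\qquad W_F(m+u)=r\xi_F(u)-(r-1)u-rz.
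\end{equation}

\subsection{The sparse case}

Here we use test sets and the reflection principle, in the manner of~\cite{F78}.

\begin{lemma}\label{lem:sparse}
Let $2\le g\le r-1$. Suppose that $p_i\le1-1/g$, $\pi_i\le(25gr)^{-2}$, $w\le2w_i$ and $|\C_i\setminus\F|<3w_i/(4g)$. Then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Put $\rho=i/(m-i+1)\le2\pi_i$ and $\lambda=n_i/(k_i+1)$. If $i\ge1$, then $\pi_i\le6p_{i-1}^2$ by Fact~\ref{fact:ratio}(i), while $p_{i-1}=(k_i+r-1)/(n_i+r)\le r/\lambda$. Hence
\begin{equation}\label{eq:rholambda}
\rho\lambda\le2r\sqrt{6\pi_i}\le\frac1{5g}.
\end{equation}
This also holds for $i=0$, when $\rho=0$.

Call an $(m-i)$-set $P\subseteq[m]$ \emph{rich} if there are $g$ members of $\F$, not necessarily distinct, with trace $P$ on $[m]$ and no common element outside $[m]$. Since $g(n_i-k_i)\ge n_i$, some $g$ sets of size $k_i$ in $[n]\setminus[m]$ have empty intersection. Applying a random permutation to them shows that, if $P$ is not rich, then at least a $1/g$ fraction of the $k$-sets with trace $P$ are missing from $\F$.

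Let $D=2(r-1)$, and call $m+1-x$ the \emph{depth} of $x\in[m]$. For $0\le\ell\le i$, let $P_\ell\subseteq[m]$ have its holes at depths $\ell+D,\ell+2D,\dots,\ell+iD$. Suppose that $P_\ell$ is not rich. Since $\F$ is shifted, a set $P$ is not rich either if its $a$-th shallowest hole has depth at least $\ell+aD$ for every $a$.

We count such sets $P$. There are $\binom{m-\ell}i\ge2^{-\ell}\binom mi$ ways to place the holes in $[m-\ell]$. The proportion of these that, for some $a\ge1$, put at least $a$ holes among the last $aD$ points of $[m-\ell]$ is at most
\[
\sum_{a\ge1}\binom{aD}a(2\pi_i)^a\le\sum_{a\ge1}(2eD\pi_i)^a\le\frac14.
\]
Consequently,
\begin{equation}\label{eq:poor}
|\C_i\setminus\F|\ge\frac3{4g}\,2^{-\ell}w_i\qquad\text{if $P_\ell$ is not rich.}
\end{equation}
By hypothesis, $P_0$ is therefore rich. Let $\ell\le i$ be largest such that $P_\ell$ is rich.

Let $A\in\F^{(z)}$ with $z\ge1$. Apply Lemma~\ref{lem:hit} to $A$ and the $g$ members witnessing that $P_\ell$ is rich, repeated so as to make $r-1$ sets. The sum of the paths does not rise after $m$, so it is nonnegative at some point $m-u\le m$. By \eqref{eq:near},
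\[
\zeta_A(u)+\tfrac12\max\{u-\ell,0\}\ge u+z.
\]
Since $\zeta_A(u)\le u$, this forces $u>\ell$ and $2\zeta_A(u)-u\ge\ell+2z$.

The walk $u\mapsto2\zeta_A(u)-u$ has steps $\pm1$ and ends at $2(i+z)-m\le\ell+2z$. By the reflection principle, there are at most $\binom m{i-\ell-z}$ possibilities for $A\cap[m]$. If $\ell=i$, this shows that $\F\subseteq\A_i$. Otherwise, \eqref{eq:rholambda} gives
\[
|\F\setminus\A_i|\le\sum_{z\ge1}\binom m{i-\ell-z}\binom{n_i}{k_i+z}\le w_i\rho^\ell\sum_{z\ge1}(\rho\lambda)^z\le\frac{2^{-\ell}w_i}{4g}.
\]
Comparing with \eqref{eq:poor} for $P_{\ell+1}$ proves \eqref{eq:goal}.
\end{proof}

\subsection{The dense case}

Bollob\'as and Thomason~\cite{BT} derived the following from the Kruskal--Katona theorem. If a family of $a$-subsets of a finite set has density $b$, and $a'\ge a\ge1$, then the $a'$-sets all of whose $a$-subsets belong to the family have density at most $b^{a'/a}$. We need a version for two coordinates. Passing to a larger density in order to gain a power is also the idea behind the stability results of Ellis, Keller and Lifshitz~\cite{EKL}.

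\begin{lemma}\label{lem:BT}
Let $\mathcal B\subseteq\binom U{a_1}\times\binom V{a_2}$ have density $b$, where $a_1,a_2\ge1$. Let $1<\gamma\le2$, $\gamma a_1\le a_1'\le|U|$ and $\gamma a_2\le a_2'\le|V|$. Then the pairs $(Y',Z')\in\binom U{a_1'}\times\binom V{a_2'}$ with $\binom{Y'}{a_1}\times\binom{Z'}{a_2}\subseteq\mathcal B$ have density at most $4b^{(1+\gamma)/2}$.
\end{lemma}

\begin{proof}
Let $b(Y)$ be the density of the row of $\mathcal B$ indexed by $Y\in\binom U{a_1}$. Call $Y$ \emph{heavy} if $b(Y)>\sqrt b$, and \emph{light} otherwise. For a uniformly random $Z'$, let $v_1(Z')$ be the proportion of all $Y$ that are heavy and satisfy $\{Y\}\times\binom{Z'}{a_2}\subseteq\mathcal B$. Define $v_2(Z')$ in the same way for light $Y$.

Markov's inequality gives $v_1\le\sqrt b$. The Bollob\'as--Thomason inequality in each row gives $\E v_1\le b$ and $\E v_2\le b^{(1+\gamma)/2}$. Applying it again for each fixed $Z'$ bounds the required density by
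\[
\E(v_1+v_2)^\gamma\le2\E v_1^\gamma+2\E v_2\le4b^{(1+\gamma)/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dense}
For every $r\ge3$ and every conjugate pair $(\pi,p)$ there is $\eta>0$ with the following property. If $m_i,n_i\ge1/\eta$, $|\pi_i-\pi|\le\eta$, $|p_i-p|\le\eta$ and $|\C_i\setminus\F|\le\eta w_i$, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Put $b=|\C_i\setminus\F|/w_i$. All constants below depend only on $r$ and $(\pi,p)$, and $\eta$ is chosen last. We first bound $\F^{(1)}$ and then reduce the other layers to it.

\emph{The first layer.} Encode each set in $\C_i$ by its $i$ holes in $[m]$ and its $k_i$ elements outside $[m]$. Let $\mathcal B$ be the set of pairs encoding $\C_i\setminus\F$, and put
\[
a_1'=\left\lfloor\frac{m-i-1}{r-1}\right\rfloor,\qquad a_2'=n_i-\left\lceil\frac{k_i+1}{r-1}\right\rceil.
\]
Since $\pi<1/r$ and $p<1-1/r$, we have $a_1'\ge\gamma i$ and $a_2'\ge\gamma k_i$ for a constant $\gamma\in(1,2]$.

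Take a $k$-set $A$ with $i+1$ holes in $[m]$. Choose disjoint $a_1'$-sets $Y_1,\dots,Y_{r-1}\subseteq A\cap[m]$, and $a_2'$-sets $Z_1,\dots,Z_{r-1}\subseteq[n]\setminus[m]$ with $A\cap\bigcap_lZ_l=\emptyset$. Permute $[m]$ and $[n]\setminus[m]$ independently at random, so that $A$ and each pair $(Y_l,Z_l)$ become uniformly distributed.

Suppose that every $(Y_l,Z_l)$ contains the pair encoding some $B_l\in\F\cap\C_i$. Then
\[
|A\cap B_1\cap\dots\cap B_{r-1}|=m-(i+1)-(r-1)i=t-1,
\]
so $A\notin\F$. Lemma~\ref{lem:BT} and the union bound therefore give
\begin{equation}\label{eq:first}
|\F^{(1)}|\le4(r-1)\,b^{(1+\gamma)/2}\,w_{i,1}.
\end{equation}

\emph{A test member.} By Fact~\ref{fact:conj}(ii), we can fix $\sigma>\pi$, $\sigma'>p$ and $\beta,\beta'<1$ with
\[
1-p<\beta\le1-(r-1)\sigma,\qquad1-\pi<\beta'\le(r-1)(1-\sigma').
\]
Let $u_0$ be a large constant. With probability bounded away from zero, a random $B\in\C_i$ has $\zeta_B(u_0)=\xi_B(u_0)=0$. Given this event, Hoeffding's inequality shows that $\zeta_B(u)\le\sigma u$ and $\xi_B(u)\le\sigma'u$ for all $u$, except with probability at most $\sum_{u>u_0}2e^{-cu}\le1/2$. As $b\le\eta$, some $B\in\F\cap\C_i$ satisfies all these inequalities.

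For $z,u\ge1$, with $u$ in the range where the relevant count is defined, put
\[
\mathcal L_{z,u}=\{A\in\F^{(z)}:\zeta_A(u)\ge\beta u+z\},\qquad
\mathcal R_{z,u}=\{A\in\F^{(z)}:\xi_A(u)\ge\beta'u+z\}.
\]
Apply Lemma~\ref{lem:hit} to $A\in\F^{(z)}$ and $r-1$ copies of $B$. By \eqref{eq:near}, the set $A$ lies in $\mathcal L_{z,u}$ or $\mathcal R_{z,u}$ for some $u\ge1$.

\emph{The other layers.} Let $z\ge2$. Given $A\in\mathcal L_{z,u}$, move an element outside $[m]$ into a hole among the last $u$ points of $[m]$. Since $\F$ is shifted, the result lies in $\mathcal L_{z-1,u}$. There are at least $\beta uk_i$ such moves, and each set arises from at most $(1-\beta)u(n_i-k_i)$ of them.

Given $A\in\mathcal R_{z,u}$, move instead an element among the first $u$ points after $m$ into any hole in $[m]$. There are at least $\beta'ui$ moves, and each set in $\mathcal R_{z-1,u}$ arises from at most $(1-\beta')u(m-i)$ of them. Thus
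\[
|\mathcal L_{z,u}|\le\frac{(1-\beta)(1-p_i)}{\beta p_i}|\mathcal L_{z-1,u}|,\qquad
|\mathcal R_{z,u}|\le\frac{(1-\beta')(1-\pi_i)}{\beta'\pi_i}|\mathcal R_{z-1,u}|.
\]
Both factors are at most a constant smaller than one, because $\beta>1-p$ and $\beta'>1-\pi$.

Since $\beta>\pi$ and $\beta'>p$, Hoeffding's inequality bounds $|\mathcal L_{1,u}|$ and $|\mathcal R_{1,u}|$ by $e^{-cu}w_{i,1}$. Also $w_{i,1}=O(w_i)$ by \eqref{eq:vertical}. Together with \eqref{eq:first}, these estimates yield
\[
|\F\setminus\A_i|\le Cw_i\sum_{u\ge1}\min\{b^{(1+\gamma)/2},e^{-cu}\}.
\]
The sum is zero if $b=0$, and is $O(b^{(1+\gamma)/2}\log(1/b))$ otherwise. Since $\gamma>1$, this proves \eqref{eq:goal} for small $\eta$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:union}}\label{sec:proofs}

\subsection{The upper bound and stability}

\begin{proposition}\label{prop:stable}
Let $0<\eps<1$ and $r\ge3$. Suppose that one of the following holds.
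\begin{enumerate}
\item We have $k-t\le(1-\eps)(1-1/r)(n-t)$ and $\max\{r,t\}\ge T$, where $T$ is large in terms of $\eps$.
\item We have $t\ge\eps n$ and $d\ge T$, where $T$ is large in terms of $r$ and $\eps$.
\end{enumerate}
Let $\F\subseteq\binom{[n]}k$ be shifted and $r$-wise $t$-intersecting, with $|\F|\ge(1-1/T)M$. Then some level $i$ satisfies
\[
|\F\triangle\A_i|\le5\,(|\A_i|-|\F|).
\]
\end{proposition}

\begin{proof}
Since $\C_i\subseteq\A_i$, inequality \eqref{eq:goal} implies the conclusion. Suppose that there are counterexamples with $T\to\infty$.

Under (ii) we have $n\ge d/(r-1)\to\infty$, so the sequence has type (I). Under (i), a subsequence has type (II) if $r$ is unbounded. Otherwise we may assume that $r$ is fixed and $t\to\infty$. If $n-t$ is bounded, then a subsequence has type (III). If not, then $d\ge\eps(r-1)(n-t)$ shows that a subsequence has type (I), with $\eps/2$ in place of $\eps$.

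In each case, Proposition~\ref{prop:approx} together with Lemma~\ref{lem:sparse} or Lemma~\ref{lem:dense} gives \eqref{eq:goal} for some term. This is a contradiction.
\end{proof}

In particular, a shifted family with $|\F|\ge M$ equals some $\A_i$. Condition (ii) is the hypothesis of Theorem~\ref{thm:union} after taking complements. Since shifting preserves size, the upper bounds in both theorems follow.

\subsection{Equality cases}

It remains to undo the shifts one at a time. The hypotheses $t\ge2$ and $d\ge r$ hold in Theorem~\ref{thm:union} once $T$ is large, so the next lemma completes both proofs.

\begin{lemma}
Let $t\ge2$ and $d\ge r$. If $\F\subseteq\binom{[n]}k$ is $r$-wise $t$-intersecting and $s_{xy}(\F)$ is isomorphic to $\A_i$, then so is $\F$.
\end{lemma}

\begin{proof}
Write $s_{xy}(\F)=\A(U)=\{F\in\binom{[n]}k:|U\setminus F|\le i\}$, where $|U|=m_i$. Call a $(k-1)$-set $B$ avoiding $x$ and $y$ \emph{split} if exactly one of $B+x$ and $B+y$ lies in $\F$. If no set is split, then $\F=\A(U)$. Otherwise $x\in U$ and $y\notin U$. The split sets are then exactly those with $i$ holes in $U-x$ and $k_i$ elements in $[n]\setminus(U+y)$.

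Let $B$ and $B'$ be split sets differing by one exchange within one of these two parts. Together they have at most $i+1$ holes in the first part and at most $k_i+1$ elements in the second. Our hypotheses give
\[
m_i-1\ge(i+1)+(r-1)i,\qquad(r-1)(n_i-1-k_i)\ge k_i+1.
\]
Hence there are split sets $B_2,\dots,B_r$ whose intersection meets each of $B$ and $B'$ in exactly $t-1$ points. The members of $\F$ extending $B,B_2,\dots,B_r$ must then all use the same point of $\{x,y\}$, and likewise for $B',B_2,\dots,B_r$.

Any two split sets are joined by a sequence of such exchanges, so all of them use the same point. Therefore $\F=\A(U)$ or $\F=\A(U-x+y)$.
\end{proof}

\subsection{Product measures}

\begin{corollary}
Let $r\ge3$, $\max\{r,t\}\ge T(\eps)$ and $0<p\le(1-\eps)(1-1/r)$. Then every $r$-wise $t$-intersecting family $\F\subseteq2^{[n]}$ satisfies
\[
\mu_p(\F)\le\max_{i\ge0}\Prob\bigl(\operatorname{Bin}(t+ri,1-p)\le i\bigr).
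\]
\end{corollary}

\begin{proof}
For large $N$, apply Theorem~\ref{thm:main} to the $\lfloor pN\rfloor$-subsets of $[N]$ whose trace on $[n]$ lies in $\F$. As $N\to\infty$, their density tends to $\mu_p(\F)$. For each fixed $i$, the density of $\A_i$ tends to $\Prob(\operatorname{Bin}(t+ri,1-p)\le i)$. By Hoeffding's inequality, this density is at most $\exp(-2(1-p-1/r)^2(t+ri))$ for every $N$, so the maximum also passes to the limit.
\end{proof}

\end{document}
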